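\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\Rr}{{\mathbb R}}
\newcommand{\Cc}{{\mathbb C}}
\newcommand{\Kcal}{{\cal K}}
\newcommand{\Hcal}{{\cal H}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Curl}{curl}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Singular sets of sphere-valued minimisers\\ of anisotropic elastic energies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In three dimensions, unit-vector fields which minimise the Dirichlet energy have isolated defects. For anisotropic quadratic energies, of which the Frank--Oseen energy is the standard example, the singular set is known to have dimension less than one, and it is an old question whether it must be discrete. We determine which singular sets occur in this class of energies, for target spheres of unrestricted dimension. A compact subset of a domain in $\Rr^d$, $d\ge3$, is the singular set of a minimiser if and only if its Assouad dimension is less than $d-2$. The energy can be taken smooth and frame-indifferent, and the minimiser unique. In particular, the middle-thirds Cantor set occurs for maps from a three-dimensional ball to $S^{19}$. We also give a real-analytic frame-indifferent energy, with a six-dimensional target, which has a minimiser singular on a Cantor set. The case of the Frank--Oseen energy itself remains open.
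\end{abstract}

\section{Introduction}\label{sec:intro}

The defects of energy minimisers in the one-constant theory of nematic liquid crystals were described by Schoen and Uhlenbeck and by Brezis, Coron and Lieb.

\begin{thm}\label{thm:0}{\rm\cite{su,bcl}}
Let $u$ minimise $\int_\Omega|\nabla u|^2$ among maps from $\Omega\subset\Rr^3$ to a closed Riemannian manifold with given boundary values. Then $u$ is smooth away from a discrete subset of $\Omega$. If the target is the round $S^2$, its blow-ups at a singular point have the form $\pm Rx/|x|$ with $R\in SO(3)$.
\end{thm}

Point defects, their degrees and the minimal connections between them are accordingly the basic objects of that theory. Majumdar, Robbins and Zyskin \cite{mrz} used them to estimate the energies of nematic configurations in polyhedral cells. They passed to unequal elastic constants by bounding the Frank--Oseen energy above and below by multiples of the Dirichlet energy. Such a comparison controls the value of the minimum. It does not tell us whether the defects of a minimiser are still isolated points, and this is the question we study.

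Let $d\ge3$, let $\Omega\subset\Rr^d$ be a bounded Lipschitz domain, and let $N$ be a closed manifold. By an {\it elastic density} on $N$ we mean a positive definite quadratic form $W(y,p)$ in $p=(p_1,\dots,p_d)\in(T_yN)^d$ which depends smoothly on $y\in N$. Its energy is
\begin{equation}\label{eq:E}
 E(u)=\int_\Omega W(u,\nabla u)\,dx,\qquad u\in H^1(\Omega;N).
\end{equation}
There is no explicit dependence on $x$. A {\it minimiser} is a map of least energy among maps with its trace. Its singular set $\Sing u$ consists of the points of $\Omega$ near which it has no smooth representative.

If a subgroup $G\subset O(d)$ acts on $N$, it acts on gradients by $(g\cdot p)_\alpha=\sum_\beta g_{\alpha\beta}\,g_*p_\beta$. We call $W$ {\it $G$-invariant} if $W(gy,g\cdot p)=W(y,p)$. For $G=SO(d)$ this is frame-indifference. The motivating example is the Frank--Oseen density on $S^2$,
\begin{equation}\label{eq:FO}
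 K_1(\Div n)^2+K_2(n\cdot\Curl n)^2+K_3|n\times\Curl n|^2
 +K_-\big(\tr(\nabla n)^2-(\Div n)^2\big),
\end{equation}
where $K_-=\min_jK_j>0$. The integral of the last term depends only on the boundary values.

For harmonic maps, $\Sing u$ has dimension at most $d-3$ and is rectifiable \cite{su,nv}. Giaquinta and Giusti \cite{gg84} obtained the same dimension bound for bounded $\Rr^m$-valued minimisers when the coefficients split into a domain metric and a target metric. These results rest on a monotonicity formula. For a general elastic density, with values in a sphere or in $\Rr^m$, the known bound is $\dim\Sing u<d-2$ \cite{gg82,hkl86,hkl88}. In three dimensions this excludes line defects but leaves room for Cantor sets. Hardt, Kinderlehrer and Lin \cite{hkl88} asked whether the singularities are in fact isolated; see also \cite{bb,dfww}.

Our first result identifies the possible singular sets. Recall that the {\it Assouad dimension} $\dim_AK$ of a compact set $K$ is the infimum of the numbers $s$ with the following property: for some $C$, all $x\in K$ and all $0<r<R$, the set $K\cap B_R(x)$ can be covered by $C(R/r)^s$ balls of radius $r$.

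\begin{thm}\label{thm:1}
Let $K\subset\Omega$ be compact and nonempty. The following are equivalent.
\begin{enumerate}
\item[{\rm(i)}] $\dim_AK<d-2$.
\item[{\rm(ii)}] $K=\Sing u$ for a minimiser $u$ of some elastic density on some sphere $S^m$, $m\ge2$.
\item[{\rm(iii)}] There are a sphere $S^m$ with a linear action of $O(d)$, an $O(d)$-invariant elastic density on $S^m$, and a map $u\in H^1(\Omega;S^m)$ such that $u$ is the only minimiser with its boundary values, $u$ is real-analytic on $\overline\Omega\setminus K$, and $u$ is discontinuous at every point of $K$.
\end{enumerate}
If $d=3$ and $K$ lies on a line, one can take $m=19$ in {\rm(iii)}. In {\rm(iii)} one can also replace $S^m$ by $\Rr^m$, with $u$ bounded and $W$ equal to a multiple of $|p|^2$ outside a compact subset of $\Rr^m$.
\end{thm}

\noindent Thus the bound $d-2$ cannot be lowered. In three dimensions, every self-similar Cantor set on a line, of any dimension in $(0,1)$, is the singular set of an $S^{19}$-valued minimiser. For a unit vector $e$, so is the set $\{0\}\cup\{2^{-j}e: j\ge1\}$. On the other hand, the countable set $\{0\}\cup\{e/j: j\ge1\}$ has Assouad dimension one and is never the singular set of a sphere-valued minimiser.

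The tangent boundary conditions of \cite{mrz} do not change the conclusion. They require the director, on each face, to be fixed by the reflection in that face. In this form they make sense on any sphere with an action of $O(3)$.

\begin{cor}\label{cor:vertex}
Let $O=\{x\in\Rr^3: |x|<1,\ x_1,x_2,x_3>0\}$, and let $K\subset\overline O\cap B_1$ be compact and nonempty, with $\dim_AK<1$. There are an $O(3)$-invariant elastic density on a sphere and a map $u$, tangent on the three flat faces of $O$, with the following properties. It is the only minimiser among tangent maps with the same values on the curved face, and its set of discontinuities in $\overline O$ is $K$.
\end{cor}

The densities in Theorem~\ref{thm:1} involve smooth cut-offs, whereas (\ref{eq:FO}) is analytic. Our second result shows that analyticity does not restore discreteness.

\begin{thm}\label{thm:2}
Let $d=3$. Let $\Gamma$ be a classical Schottky group of rank $g\ge2$ acting on $\Rr^3\cup\{\infty\}$, whose limit set $K$ lies in $\Omega$ and has Hausdorff dimension less than $1/2$. Let $M$ be the connected sum of $g$ copies of $S^2\times S^1$. There is a real-analytic frame-indifferent elastic density on $N=M\times SO(3)$ which has a minimiser $u$ with $\Sing u=K$. It is the only minimiser with its boundary values, and it is real-analytic on $\overline\Omega\setminus K$.
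\end{thm}

\noindent Here $K$ is a Cantor set of positive dimension. The order parameter is an orthonormal frame, as for a biaxial medium, together with three internal variables on which rotations act trivially.

To our knowledge, no minimiser of an elastic density was previously known to have a singular set of dimension greater than $d-3$, or a non-isolated singularity when $d=3$. The classical counterexample of Giusti and Miranda \cite{gm} has a single singular point, as do the examples in \cite{sy,ms} for convex functions of the gradient. Large singular sets were known for linear systems whose coefficients are merely measurable in $x$ \cite{jms}. They were also known for weaker notions than minimality: see Simon \cite{simon} for stable minimal hypersurfaces, and Jiang, Li and Yu \cite{jly} for stationary harmonic maps.

Minimality will be proved by writing $W$ as the sum of a null Lagrangian and a nonnegative form which vanishes on $u$. This is the method of Lin's proof \cite{lin} that $x/|x|$ is minimising. Null Lagrangians were used to build singular minimisers by \v Sver\'ak and Yan \cite{sy}, and the idea of reading the coefficients off the solution goes back to \cite{gm}. The new ingredient is a pair of scale-invariant first-order systems which carry a positive null Lagrangian and have solutions with fractal singular sets. The first is satisfied by the normalised derivatives of a positive harmonic function. The second is satisfied by the frame field of a conformal map into a manifold of positive scalar curvature.

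We do not settle the question for (\ref{eq:FO}), nor for any other density on $S^2$. Our results show that a proof of discreteness there must use more than positivity, analyticity and frame-indifference. For recent work on (\ref{eq:FO}), see \cite{dfww} on boundary regularity and \cite{bl} on the minimality of $x/|x|$.

Section~\ref{sec:upper} proves that (ii) implies (i) in Theorem~\ref{thm:1}. Section~\ref{sec:presc} reduces the rest of that theorem, and Corollary~\ref{cor:vertex}, to two lemmas, which are proved in Sections~\ref{sec:cal} and~\ref{sec:state}. Theorem~\ref{thm:2} is proved in Section~\ref{sec:analytic}. The Appendix recalls the derivation of a standard energy estimate.

\section{Upper bound for the singular set}\label{sec:upper}

We use two known facts. The first is the small-energy regularity theorem \cite{luckhaus,hkl88}; see \cite{gg82} for the target $\Rr^m$. Given an elastic density, there is $\epsilon_0>0$ such that every minimiser satisfies
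\begin{equation}\label{eq:eps}
 \int_{B_r(x)}|\nabla u|^2\ge\epsilon_0r^{d-2}
 \quad\text{whenever $x\in\Sing u$ and $B_r(x)\subset\Omega$.}
\end{equation}
In particular, $\Sing u$ has zero $(d-2)$-dimensional Hausdorff measure. The second fact holds for $N=S^m$, $m\ge2$. There are $q>2$ and $C$ such that
\begin{equation}\label{eq:high}
 \int_{B_r(x)}|\nabla u|^q\le Cr^{d-q}\quad\text{whenever $B_{4r}(x)\subset\Omega$}
\end{equation}
(see \cite{hkl88} and the Appendix).

\begin{proof}[Proof of Theorem~\ref{thm:1}, {\rm(ii)} $\Rightarrow$ {\rm(i)}]
Let $x\in K$ and $0<r<R<\frac18\dist(K,\partial\Omega)$. Choose a maximal $r$-separated set $x_1,\dots,x_n$ in $K\cap B_R(x)$. The balls $B_r(x_i)$ cover $K\cap B_R(x)$, while the balls $B_{r/2}(x_i)$ are disjoint and lie in $B_{2R}(x)$. By (\ref{eq:eps}) and H\"older's inequality, the integral of $|\nabla u|^q$ over each $B_{r/2}(x_i)$ is at least $cr^{d-q}$. So (\ref{eq:high}) gives $n\le C(R/r)^{d-q}$. Larger values of $R$ only affect the constant, since $K$ is compact. Hence $\dim_AK\le d-q<d-2$.
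\end{proof}

\section{Minimisers with prescribed singular set}\label{sec:presc}

In this section and the next, $N$ is a closed real-analytic manifold or a Euclidean space. Let $\sigma^{\alpha\beta}=-\sigma^{\beta\alpha}$, $1\le\alpha,\beta\le d$, be smooth one-forms on an open subset of $N$, and set
\begin{equation}\label{eq:Q}
 Q(y,p)=\frac12\sum_{\alpha,\beta}d\sigma^{\alpha\beta}(p_\alpha,p_\beta).
\end{equation}
For a smooth map $v$ we have
\begin{equation}\label{eq:div}
 Q(v,\nabla v)=\Div Z,\qquad Z^\alpha=\sum_\beta\sigma^{\alpha\beta}(\partial_\beta v),
\end{equation}
because the second derivatives of $v$ cancel by antisymmetry.

\begin{defn}
A {\it calibrated system} on $N$ consists of the following data:
\begin{itemize}
\item a compact set $\Kcal\subset N$;
\item linear maps $L(y)$ from $(T_yN)^d$ to a fixed Euclidean space, real-analytic in $y$ near $\Kcal$;
\item forms $\sigma^{\alpha\beta}$ as above, defined near $\Kcal$.
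\end{itemize}
We require that
\begin{equation}\label{eq:pos}
 Q(y,p)>0\quad\text{whenever $y\in\Kcal$ and $0\ne p\in\ker L(y)$.}
\end{equation}
A {\it solution} is an $H^1$ map $u$ with values in $\Kcal$ such that $L(u)\nabla u=0$ almost everywhere. If a compact group $G\subset O(d)$ acts analytically on $N$, the system is {\it $G$-invariant} when $G$ preserves $\Kcal$ and the family of subspaces $\ker L(y)$, $y\in\Kcal$.
\end{defn}

\begin{lem}\label{lem:cal}
Given a $G$-invariant calibrated system, there is a $G$-invariant elastic density $W$ with the following property. If $u$ is a solution on an open ball containing $\overline\Omega$, then $u|_\Omega$ is the only minimiser with its boundary values.

If $\Kcal=N$ and the $\sigma^{\alpha\beta}$ are analytic, then $W$ is analytic. If $N$ is a Euclidean space on which $G$ acts orthogonally, then $W$ is a multiple of $|p|^2$ outside a compact set.
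\end{lem}

\noindent The second lemma supplies the system and its solution.

\begin{lem}\label{lem:state}
Let $K\subset\Rr^d$ be compact and nonempty, with $\dim_AK<d-2$. There are a Euclidean space $Y$ with an orthogonal action of $O(d)$, an $O(d)$-invariant calibrated system on $Y$, and a solution $u\in H^1_{\rm loc}(\Rr^d;Y)$ which is real-analytic off $K$ and has no representative continuous at any point of $K$.

If $K$ is invariant under a finite subgroup of $O(d)$, then $u$ can be taken equivariant under that subgroup. If $d=3$ and $K$ lies on a line, one can take $\dim Y=19$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
It is clear that (iii) implies (ii), and Section~\ref{sec:upper} shows that (ii) implies (i). Assume (i). Lemmas~\ref{lem:state} and~\ref{lem:cal} give (iii) with the target $Y=\Rr^m$.

For the sphere, identify $Y$ by stereographic projection with the complement of a pole in the unit sphere $S^m\subset Y\oplus\Rr$. This identification is analytic and $O(d)$-equivariant. It turns the system into an invariant calibrated system on $S^m$, to which we apply Lemma~\ref{lem:cal}.
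\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:vertex}]
Let $G_0$ be the group generated by the three coordinate reflections. The set $G_0K$ has the same Assouad dimension as $K$. Apply the preceding proof to $G_0K\subset B_1$, with $u$ equivariant under $G_0$. Equivariance makes $u$ tangent on the flat faces of $O$. It also shows that $u|_{\overline O}$ is discontinuous exactly on $K$.

A tangent competitor $v$ on $O$ extends to $B_1$ by $v(gx)=gv(x)$, $g\in G_0$. The tangent condition says that the traces match across the coordinate planes, so the extension is in $H^1$. It has the trace of $u$ on $\partial B_1$, and its energy is eight times that of $v$. Minimality and uniqueness on $O$ therefore follow from those on $B_1$.
\end{proof}

\section{Energies from calibrated systems}\label{sec:cal}

\begin{proof}[Proof of Lemma~\ref{lem:cal}]
\noindent{\it Step 1. Definition of $W$}\quad
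Choose a smooth function $\chi\ge0$ which equals $1$ near $\Kcal$ and has compact support in the set where $L$ and $\sigma$ are defined. Choose a smooth function $\eta\ge0$ whose zero set is $\Kcal$; in the Euclidean case, take $\eta=1$ outside a compact set. If $\Kcal=N$, take $\chi=1$ and $\eta=0$. Replace $\sigma$ by $\chi\sigma$, which does not change $Q$ over $\Kcal$, and put
\begin{equation}\label{eq:P}
 P(y,p)=\chi(y)|L(y)p|^2+\eta(y)|p|^2 .
\end{equation}
For $p\neq0$, this vanishes exactly when $y\in\Kcal$ and $p\in\ker L(y)$.

By (\ref{eq:pos}), $Q$ is positive on a neighbourhood of $\{P=0\}$ in the bundle $\{|p|=1\}$. Off that neighbourhood, $P$ is bounded below and $Q$ is bounded. Hence, for a large constant $A$,
\begin{equation}\label{eq:W}
 W=Q+AP
\end{equation}
is positive definite.

Now average $W$, $Q$ and $P$ over $G$. The average of $Q$ is again of the form (\ref{eq:Q}). The average of $P$ is nonnegative and has the same zero set as $P$, since the system is invariant. We keep the same letters for the averages. The last two assertions of the lemma are clear from this construction.\medskip

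\noindent{\it Step 2. Minimality}\quad
Embed $N$ in some $\Rr^k$, and extend the $\sigma^{\alpha\beta}$ to compactly supported forms on $\Rr^k$. Suppose that smooth $\Rr^k$-valued maps $v_j$ converge to $v$ in $H^1_{\rm loc}$. The coefficients in (\ref{eq:div}) are bounded and continuous, so both sides pass to the limit. Thus (\ref{eq:div}) holds in the sense of distributions for every $v\in H^1_{\rm loc}(\Rr^d;\Rr^k)$.

Let $u,v\in H^1(\Omega;N)$ have the same trace. Extend both by the same $\Rr^k$-valued $H^1$ map outside $\Omega$, and test (\ref{eq:div}) with a cut-off equal to $1$ near $\overline\Omega$. This gives $\int_\Omega Q(v,\nabla v)=\int_\Omega Q(u,\nabla u)$. If $P(u,\nabla u)=0$ almost everywhere, as it is for a solution, it follows that
\begin{equation}\label{eq:excess}
 E(v)-E(u)=A\int_\Omega P(v,\nabla v)\,dx\ge0 .
\end{equation}

\noindent{\it Step 3. Uniqueness}\quad
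Let $u$ be a solution on a ball $U\supset\overline\Omega$, and let $v$ be a minimiser on $\Omega$ with the same trace. Extend $v$ by $u$ to $U$. By (\ref{eq:excess}), $P(v,\nabla v)=0$ almost everywhere in $U$. Step 2, applied on $U$, shows that both $u$ and $v$ are minimisers on $U$. By (\ref{eq:eps}), both are smooth on an open set $U'$ whose complement in $U$ has zero $(d-2)$-dimensional measure. In particular, $U'$ is connected.

On $U'$ we have $\eta(v)\nabla v=0$, so $\eta(v)^2$ is constant. It vanishes outside $\overline\Omega$, where $v=u$. Hence $v$ takes values in $\Kcal$, and $L(v)\nabla v=0$ on $U'$.

In an analytic chart, write $L(y)p=\sum_\alpha L_\alpha(y)p_\alpha$. Then
\begin{equation}\label{eq:second}
 \sum_{\alpha,\beta}\partial_\alpha\big(L_\alpha(v)^TL_\beta(v)\,\partial_\beta v\big)=0 .
\end{equation}
By (\ref{eq:Q}), $Q$ vanishes on every $p$ of the form $p_\alpha=\xi_\alpha w$. By (\ref{eq:pos}), no nonzero $p$ of this form lies in $\ker L(y)$, $y\in\Kcal$. So $\sum_\alpha\xi_\alpha L_\alpha$ is injective for $\xi\ne0$, and (\ref{eq:second}) is a strongly elliptic system with analytic coefficients. Smooth solutions of such systems are analytic \cite{morrey}.

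The same reasoning applies to $u$. The two maps are therefore analytic on the connected set $U'$ and agree on $U'\setminus\overline\Omega$. Hence they coincide.
\end{proof}

\section{Constructing singular solutions}\label{sec:state}

Throughout this section, $\rho(x)=\dist(x,K)$ and $s$ is fixed with $\dim_AK<s<d-2$. We first find a positive harmonic function on $\Rr^d\setminus K$ from whose derivatives the distance $\rho$ can be read off (Section~\ref{sec:H}). We then write down the system satisfied by its normalised derivatives (Section~\ref{sec:sys}), and calibrate that system (Section~\ref{sec:pf}).

\subsection{A harmonic function with poles on $K$}\label{sec:H}

Since $s>\dim_AK$, a theorem of Vol'berg and Konyagin \cite{vk} provides a probability measure $\nu$ with support $K$ such that
\begin{equation}\label{eq:VK}
 \nu(B_R(x))\le C(R/r)^s\,\nu(B_r(x))\qquad(x\in K,\ 0<r\le R).
\end{equation}
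If $K$ is invariant under a finite subgroup of $O(d)$, we average $\nu$ over that subgroup, which preserves (\ref{eq:VK}). Let
\begin{equation}\label{eq:H}
 H(x)=\int|x-z|^{2-d}\,d\nu(z).
\end{equation}
This function is positive and harmonic off $K$. Differentiating the kernel gives
\begin{equation}\label{eq:Hupper}
 \rho^k|\nabla^kH|\le C_kH\qquad(k\ge1).
\end{equation}

We claim that there are an integer $\ell\ge3$ and a constant $c>0$ such that
\begin{equation}\label{eq:Hlower}
 \sum_{k=2}^{\ell-1}\rho^k|\nabla^kH|\ge cH\quad\text{on $\Rr^d\setminus K$.}
\end{equation}
Suppose not. Then there are points $x_j\notin K$, with $\rho_j=\rho(x_j)$, such that the functions $H_j(x)=H(x_j+\rho_jx)/H(x_j)$ satisfy $|\nabla^kH_j(0)|\le1/j$ for $2\le k\le j$.

Each $H_j$ is the potential (\ref{eq:H}) of a measure $\nu_j$ supported on $K_j=(K-x_j)/\rho_j$. This set misses the open unit ball and meets the unit sphere. The measure $\nu_j$ satisfies (\ref{eq:VK}) with the same constant, and $\int|z|^{2-d}d\nu_j=1$. It follows that $\nu_j(B_2)\le2^{d-2}$. Applying (\ref{eq:VK}) at a point of $K_j$ on the unit sphere, we get $\nu_j(B_R)\le CR^s$ for $R\ge2$. As $s<d-2$,
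\[
 \int_{|z|\ge R}|z|^{2-d}\,d\nu_j\le CR^{s+2-d}\qquad\text{uniformly in $j$.}
\]
So a subsequence converges weakly to a measure $\nu_\infty$ with $\int|z|^{2-d}d\nu_\infty=1$. The $H_j$ converge smoothly near $0$ to its potential $H_\infty$, and all derivatives of $H_\infty$ of order at least two vanish at $0$.

Every point in the support of $\nu_\infty$ is a limit of points of the $K_j$. The covering bounds for $K$ are scale-invariant and pass to this limit, so the support has dimension at most $s<d-2$. Its complement is therefore connected and has full measure. By analytic continuation, $H_\infty$ is affine on that complement. This is impossible, because $-\Delta H_\infty$ is a positive multiple of $\nu_\infty\ne0$. The claim is proved.

If $d=3$ and $K$ lies on a line, then (\ref{eq:Hlower}) holds with $\ell=3$. Indeed, given $x$, there is a unit vector $e$ orthogonal to $x-z$ for all $z\in K$. Then
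\[
 -\partial_e^2H(x)=\int|x-z|^{-3}d\nu(z)\ge(2\rho)^{-3}\nu(B_{2\rho}(x)).
\]
On the other hand, summing (\ref{eq:VK}) over dyadic radii about a point of $K$ nearest to $x$ gives $H(x)\le C\rho^{-1}\nu(B_{2\rho}(x))$.

\subsection{The first-order system}\label{sec:sys}

Let $\Hcal_k$ be the space of symmetric trace-free $k$-tensors on $\Rr^d$, so that $\Hcal_1=\Rr^d$. We write $Te$ for the contraction of the last index of a tensor $T$ with a vector $e$, and $\langle\cdot,\cdot\rangle$ for the usual inner product of tensors. The standard basis of $\Rr^d$ is $e_1,\dots,e_d$. Let
\begin{equation}\label{eq:Y}
 Y=\Hcal_1\oplus\dots\oplus\Hcal_\ell\oplus\Cc\oplus\Cc,\qquad y=(y_1,\dots,y_\ell,\zeta,\zeta').
\end{equation}
The group $O(d)$ acts on the tensors in the usual way, and trivially on $\zeta,\zeta'$. For $d=\ell=3$ we have $\dim Y=3+5+7+4=19$.

Let $h$ be any positive harmonic function, considered on an open set where the tensors $\nabla^kh$, $2\le k\le\ell-1$, do not vanish simultaneously. Define $\lambda>0$ and tensor fields $y_k$ by
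\begin{equation}\label{eq:lambda}
 y_k=\frac{\nabla^kh}{h\lambda^k}\in\Hcal_k\quad(1\le k\le\ell+1),\qquad
 \sum_{k=2}^{\ell-1}|y_k|^2=1 .
\end{equation}
The second condition determines $\lambda$ uniquely, and $\lambda$ is analytic by the implicit function theorem. A {\it state map} of $h$ is a map of the form
\begin{equation}\label{eq:statemap}
 u_h=\big(y_1,\dots,y_\ell,\ e^{i(\log\lambda+c_1)},\ e^{i(\log h+c_2)}\big),\qquad c_1,c_2\in\Rr .
\end{equation}

Where $\zeta\zeta'\neq0$, introduce on $Y$ the one-forms
\begin{equation}\label{eq:forms}
 d\theta={\rm Im}\,\frac{d\zeta}{\zeta},\qquad d\phi={\rm Im}\,\frac{d\zeta'}{\zeta'},\qquad
 a_k=dy_k+y_k(k\,d\theta+d\phi).
\end{equation}
The form $a_k$ takes values in $\Hcal_k$. For $p\in Y^d$, let $a_k(p)$ be the $(k+1)$-tensor defined by $a_k(p)e_\beta=a_k(p_\beta)$. In the same way, $d\theta(p)$ and $d\phi(p)$ are vectors. Differentiating (\ref{eq:lambda}), we find that every state map satisfies
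\begin{equation}\label{eq:stateeq}
 d\phi(\nabla u_h)=\lambda y_1,\qquad a_k(\nabla u_h)=\lambda y_{k+1}\quad(1\le k\le\ell).
\end{equation}

We now remove $\lambda$ and $y_{\ell+1}$ from these equations. For $R>0$, let $\Kcal\subset Y$ be the compact set given by
\begin{equation}\label{eq:Kcal}
 \sum_{k=2}^{\ell-1}|y_k|^2=|\zeta|^2=|\zeta'|^2=1,\qquad|y_1|\le R,\quad|y_\ell|\le R .
\end{equation}
Put
\[
 t(p)=\sum_{k=2}^{\ell-1}\langle a_{k-1}(p),y_k\rangle,\qquad X(p)=a_\ell(p).
\]
Let $L(y)p=0$ be the following list of linear equations in $p$:
\begin{enumerate}
\item[(a)] each $p_\beta$ is annihilated by the differentials of $\sum_{k=2}^{\ell-1}|y_k|^2$, $|\zeta|^2$ and $|\zeta'|^2$;
\item[(b)] $d\phi(p)=t(p)\,y_1$, and $a_k(p)=t(p)\,y_{k+1}$ for $1\le k\le\ell-1$;
\item[(c)] $X(p)\in\Hcal_{\ell+1}$.
\end{enumerate}
The coefficients are analytic near $\Kcal$, and both $\Kcal$ and the equations are $O(d)$-invariant. By (\ref{eq:stateeq}), every state map satisfies (a)--(c), with $t=\lambda$ and $X=\lambda y_{\ell+1}$.

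Let $y\in\Kcal$ and $p\in\ker L(y)$. Substituting (b) into the first equation of (a) gives
\begin{equation}\label{eq:dtheta}
 \Big(\sum_{k=2}^{\ell-1}k|y_k|^2\Big)d\theta(p_\beta)
 =t\Big(\sum_{k=2}^{\ell-1}\langle y_k,y_{k+1}e_\beta\rangle-y_1\cdot e_\beta\Big).
\end{equation}
The factor on the left is at least $2$. So $p$ is determined by the pair $(t,X)$, and
\begin{equation}\label{eq:pbound}
 |d\theta(p)|+|d\phi(p)|\le C|t|,\qquad|p|\le C(|t|+|X|),
\end{equation}
where $C$ depends only on $d$, $\ell$ and $R$.

Conversely, let $y\in\Kcal$, $t>0$ and $X\in\Hcal_{\ell+1}$. The polynomial
\begin{equation}\label{eq:poly}
 h(x)=1+\sum_{k=1}^\ell\frac{t^k}{k!}\,y_k(x,\dots,x)+\frac{t^\ell}{(\ell+1)!}\,X(x,\dots,x)
\end{equation}
is harmonic, is positive near $0$, and has $\lambda(0)=t$. For suitable $c_1,c_2$, its state map satisfies $u_h(0)=y$, and $\nabla u_h(0)$ is the element of $\ker L(y)$ with parameters $(t,X)$.

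Thus $p\mapsto(t,X)$ is a linear isomorphism from $\ker L(y)$ onto $\Rr\times\Hcal_{\ell+1}$, and every element of $\ker L(y)$ with $t>0$ is the gradient of a state map. This allows us to evaluate $Q$ on $\ker L(y)$ by computing the divergence (\ref{eq:div}) along state maps.

\subsection{Proof of Lemma \ref{lem:state}}\label{sec:pf}

\begin{proof}
We construct the calibration in Steps 1--3 and the solution in Step 4.\medskip

\noindent{\it Step 1. A null Lagrangian which controls $y_1$}\quad
For $y\in Y$, define the $d\times d$ matrix
\[
 S_{\alpha\beta}=\sum_{k=2}^{\ell-1}\langle y_ke_\alpha,y_ke_\beta\rangle .
\]
It is symmetric and nonnegative, and it has trace one when $\sum_{k=2}^{\ell-1}|y_k|^2=1$. In that case $I-S$ is invertible. For otherwise $S=e\otimes e$ for a unit vector $e$, so that $y_ke'=0$ for all $e'\perp e$ and $2\le k\le\ell-1$. By symmetry, each such $y_k$ is then a multiple of $e^{\otimes k}$. Being trace-free, it is zero, which contradicts the normalisation.

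Near $\Kcal$ we may therefore define $w=-(I-S)^{-1}y_1$ and
\begin{equation}\label{eq:sigma0}
 \sigma_0^{\alpha\beta}=\sum_{k=2}^{\ell-1}
 \Big(w^\alpha\langle y_ke_\beta,a_{k-1}\rangle-w^\beta\langle y_ke_\alpha,a_{k-1}\rangle\Big).
\end{equation}
Along a state map, $a_{k-1}(\partial_\beta u_h)=\lambda y_ke_\beta$. So the vector field associated with $\sigma_0$ by (\ref{eq:div}) is
\[
 Z_0=\lambda(I-S)w=-\lambda y_1=-\nabla\log h .
\]
Since $h$ is harmonic, the corresponding form $Q_0$ satisfies
\begin{equation}\label{eq:Q0}
 Q_0(u_h,\nabla u_h)=-\Delta\log h=\frac{|\nabla h|^2}{h^2}=\lambda^2|y_1|^2 .
\end{equation}

\noindent{\it Step 2. Null Lagrangians which control the higher tensors}\quad
For $1\le k\le\ell$, let
\begin{equation}\label{eq:sigmak}
 \sigma_k^{\alpha\beta}=\langle y_ke_\beta,a_ke_\alpha\rangle-\langle y_ke_\alpha,a_ke_\beta\rangle .
\end{equation}
Along a state map, $a_k(\partial_\beta u_h)=\lambda y_{k+1}e_\beta$. On summing over $\beta$, the second term of (\ref{eq:sigmak}) produces a trace of $y_{k+1}$ and so drops out. Hence
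\[
 Z_k^\alpha=\lambda\langle y_k,y_{k+1}e_\alpha\rangle
 =\frac{\partial_\alpha|\nabla^kh|^2}{2h^2\lambda^{2k}} .
\]
Since $\Delta|\nabla^kh|^2=2|\nabla^{k+1}h|^2$, we get
\[
 Q_k(u_h,\nabla u_h)=\lambda^2|y_{k+1}|^2-2Z_k\cdot(\nabla\log h+k\nabla\log\lambda).
\]
At a point where $u_h\in\Kcal$, (\ref{eq:pbound}) bounds the last bracket by $C\lambda$, while $|Z_k|\le\lambda|y_k||y_{k+1}|$. At such a point, therefore,
\begin{equation}\label{eq:Qk}
 Q_k(u_h,\nabla u_h)\ge\lambda^2\big(\tfrac12|y_{k+1}|^2-C_1|y_k|^2\big),
\end{equation}
where $C_1\ge1$ depends only on $d$, $\ell$ and $R$.\medskip

\noindent{\it Step 3. Positivity}\quad
Let $\epsilon=1/(4C_1)$ and $\sigma=\sum_{k=0}^\ell\epsilon^k\sigma_k$. Adding (\ref{eq:Q0}) and the inequalities (\ref{eq:Qk}) with these weights, we obtain
\[
 Q(u_h,\nabla u_h)\ge\lambda^2\Big(\tfrac34|y_1|^2+\tfrac14\sum_{k=2}^{\ell}\epsilon^{k-1}|y_k|^2
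 +\tfrac12\epsilon^\ell|y_{\ell+1}|^2\Big)
\]
at any point where $u_h\in\Kcal$. By the normalisation in (\ref{eq:lambda}), the right-hand side is at least $\frac14\epsilon^\ell(\lambda^2+\lambda^2|y_{\ell+1}|^2)$. Using the polynomials (\ref{eq:poly}), we conclude that
\begin{equation}\label{eq:Qpos}
 Q(y,p)\ge\tfrac14\epsilon^\ell\big(t^2+|X|^2\big)
\end{equation}
for $y\in\Kcal$ and $p\in\ker L(y)$ with $t>0$. Both sides are even and continuous in $p$, so (\ref{eq:Qpos}) holds on all of $\ker L(y)$. With (\ref{eq:pbound}), this gives (\ref{eq:pos}). Thus $(\Kcal,L,\sigma)$ is an $O(d)$-invariant calibrated system for every $R$.\medskip

\noindent{\it Step 4. The solution}\quad
Let $u$ be the state map of the function $H$ in (\ref{eq:H}), with $c_1=c_2=0$. By (\ref{eq:Hlower}), it is defined and analytic on $\Rr^d\setminus K$. It is equivariant under any subgroup of $O(d)$ which preserves $\nu$.

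Comparing the normalisation in (\ref{eq:lambda}) with (\ref{eq:Hlower}) and (\ref{eq:Hupper}) gives
\begin{equation}\label{eq:comp}
 c/\rho\le\lambda\le C/\rho .
\end{equation}
By (\ref{eq:Hupper}) again, $y_1,\dots,y_{\ell+1}$ are bounded. We fix $R$ so large that $u$ takes values in $\Kcal$. Then (\ref{eq:pbound}) gives $|\nabla u|\le C/\rho$.

For small $r$, the $r$-neighbourhood of $K$ has volume at most $Cr^{d-s}$. As $s<d-2$, the function $\rho^{-2}$ is locally integrable. Since $K$ is closed and has zero $(d-1)$-dimensional measure, it follows that $u\in H^1_{\rm loc}(\Rr^d;Y)$. So $u$ is a solution of the system.

Finally, let $B$ be any ball centred at a point of $K$. The set $B\setminus K$ is connected, and by (\ref{eq:comp}) the continuous function $\log\lambda$ is unbounded on it. So the component $e^{i\log\lambda}$ of $u$ takes every value in the unit circle on $B\setminus K$. Hence no representative of $u$ is continuous at the centre of $B$.
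\end{proof}

\section{An analytic example}\label{sec:analytic}

A classical Schottky group $\Gamma$ of rank $g$ is specified by $g$ pairs of closed round balls in $\Rr^3$, all disjoint. It is generated by orientation-preserving M\"obius maps, one for each pair, taking the exterior of one ball onto the interior of the other. For $g\ge2$, the limit set $K$ is a Cantor set of Hausdorff dimension $\delta>0$. One has $\delta<1/2$ when the balls are small enough compared with the distances between them. The quotient
\[
 M=\big((\Rr^3\cup\{\infty\})\setminus K\big)/\Gamma
\]
is the connected sum of $g$ copies of $S^2\times S^1$.

By the work of Sullivan \cite{sullivan}, there is a finite measure $\mu$ with support $K$ such that
\begin{equation}\label{eq:PS}
 \mu(\gamma F)=\int_F|\gamma'|^\delta\,d\mu,\qquad
 cr^\delta\le\mu(B_r(z))\le Cr^\delta
\end{equation}
for $\gamma\in\Gamma$, Borel sets $F\subset K$, $z\in K$ and $0<r\le1$. The link between $\delta<1/2$ and positive scalar curvature is due to Schoen and Yau \cite{schoenyau}. The explicit metric in Step 1 below is Nayatani's \cite{nayatani}; we include the short computation.

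\begin{proof}[Proof of Theorem~\ref{thm:2}]
\noindent{\it Step 1. A metric on $M$}\quad
For $x\in\Rr^3\setminus K$, let
\begin{equation}\label{eq:nay}
 \lambda(x)=\Big(\int|x-z|^{-2\delta}\,d\mu(z)\Big)^{1/\delta}.
\end{equation}
The identity $|\gamma x-\gamma z|^2=|\gamma'(x)||\gamma'(z)||x-z|^2$ and (\ref{eq:PS}) give $\lambda(\gamma x)|\gamma'(x)|=\lambda(x)$. So $\lambda^2dx^2$ descends to a real-analytic metric on $M$.

Let $b_z=-2(x-z)/|x-z|^2$, and let a bar denote the average over $z$ with respect to the probability measure proportional to $|x-z|^{-2\delta}d\mu(z)$. Since $\Div b_z=-\frac12|b_z|^2$, differentiation of (\ref{eq:nay}) gives
\[
 \nabla\log\lambda=\overline{b_z},\qquad
 \Delta\log\lambda=-\tfrac12\overline{|b_z|^2}+\delta V,\qquad
 V=\overline{|b_z|^2}-\big|\over\!\!\phantom{b}\right.
\]
\end{proof}
\end{document}

The last display above was garbled, so here is the proof of Theorem~\ref{thm:2} again in full, followed by the rest of the paper. This text replaces everything from the start of that proof onwards.

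\begin{proof}[Proof of Theorem~\ref{thm:2}]
\noindent{\it Step 1. A metric on $M$}\quad
For $x\in\Rr^3\setminus K$, let
\begin{equation}\label{eq:nay2}
 \lambda(x)=\Big(\int|x-z|^{-2\delta}\,d\mu(z)\Big)^{1/\delta}.
\end{equation}
The identity $|\gamma x-\gamma z|^2=|\gamma'(x)||\gamma'(z)||x-z|^2$ and (\ref{eq:PS}) give $\lambda(\gamma x)|\gamma'(x)|=\lambda(x)$. So $\lambda^2dx^2$ descends to a real-analytic metric on $M$.

Let $b_z=-2(x-z)/|x-z|^2$, and let $[\,\cdot\,]$ denote the average over $z$ with respect to the probability measure proportional to $|x-z|^{-2\delta}d\mu(z)$. Let $V=[|b_z|^2]-|[b_z]|^2$ be the variance of $b_z$. It is positive, because $z\mapsto b_z$ is injective and $\mu$ is not a point mass. Since $\Div b_z=-\frac12|b_z|^2$, differentiation of (\ref{eq:nay2}) gives
\[
 \nabla\log\lambda=[b_z],\qquad \Delta\log\lambda=-\tfrac12[|b_z|^2]+\delta V .
\]
The scalar curvature of $M$ therefore satisfies
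\begin{equation}\label{eq:scal}
 \lambda^2\Scal=-4\Delta\log\lambda-2|\nabla\log\lambda|^2=(2-4\delta)V>0 .
\end{equation}
As $M$ is compact, $\Scal$ has a positive lower bound. Since $|b_z|\le2/\rho$, where $\rho=\dist(\cdot,K)$, we also obtain
\begin{equation}\label{eq:lb}
 \lambda+|\nabla\log\lambda|\le C/\rho .
\end{equation}

\noindent{\it Step 2. The calibrated system}\quad
Let $N$ be the bundle of oriented orthonormal frames of $M$, with $SO(3)$ acting by rotation of frames. Oriented three-manifolds are parallelisable, so $N\cong M\times SO(3)$. The canonical forms $\vartheta^\alpha$ and the Levi-Civita connection forms $\omega^{\alpha\beta}=-\omega^{\beta\alpha}$ make up an analytic coframe on $N$, and
\begin{equation}\label{eq:structure}
 d\vartheta^\alpha=-\sum_\beta\omega^{\alpha\beta}\wedge\vartheta^\beta,\qquad
 d\omega^{\alpha\beta}=-\sum_\gamma\omega^{\alpha\gamma}\wedge\omega^{\gamma\beta}+{\cal R}^{\alpha\beta},
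\end{equation}
where ${\cal R}^{\alpha\beta}$ are the curvature forms.

Consider those $p\in(T_yN)^3$ for which there are $t\in\Rr$ and $b\in\Rr^3$ with
\begin{equation}\label{eq:conf}
 \vartheta^\alpha(p_\gamma)=t\,\delta_{\alpha\gamma},\qquad
 \omega^{\alpha\beta}(p_\gamma)=b_\beta\,\delta_{\alpha\gamma}-b_\alpha\,\delta_{\beta\gamma}.
\end{equation}
In the coframe, these $p$ form a fixed four-dimensional subspace, which is $SO(3)$-invariant. Let $L$ be the orthogonal projection onto its complement. Take $\Kcal=N$ and $\sigma^{\alpha\beta}=\omega^{\alpha\beta}$.

For $p$ as in (\ref{eq:conf}), we have $\sum_{\alpha,\beta}{\cal R}^{\alpha\beta}(p_\alpha,p_\beta)=t^2\Scal$, and
\[
 \sum_{\alpha,\beta,\gamma}\omega^{\alpha\gamma}(p_\alpha)\,\omega^{\gamma\beta}(p_\beta)=-4|b|^2,\qquad
 \sum_{\alpha,\beta,\gamma}\omega^{\alpha\gamma}(p_\beta)\,\omega^{\gamma\beta}(p_\alpha)=-2|b|^2 .
\]
Substituting (\ref{eq:structure}) into (\ref{eq:Q}) therefore gives
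\begin{equation}\label{eq:Qconf}
 Q(y,p)=\tfrac12t^2\Scal+|b|^2 .
\end{equation}
This is positive unless $p=0$. So we have an analytic $SO(3)$-invariant calibrated system with $\Kcal=N$.\medskip

\noindent{\it Step 3. The solution}\quad
Let $f:\Rr^3\setminus K\to M$ be the quotient map, and let $u(x)$ be the frame $(\lambda^{-1}\partial_\alpha f)_{\alpha=1,2,3}$ at $f(x)$. Then $u^*\vartheta^\alpha=\lambda\,dx^\alpha$. The first equation in (\ref{eq:structure}) determines the connection forms, and gives
\[
 u^*\omega^{\alpha\beta}=b_\beta\,dx^\alpha-b_\alpha\,dx^\beta,\qquad b=\nabla\log\lambda .
\]
So $\nabla u$ satisfies (\ref{eq:conf}) with $t=\lambda$, and $|\nabla u|\le C/\rho$ by (\ref{eq:lb}).

By (\ref{eq:PS}), the $r$-neighbourhood of $K$ has volume at most $Cr^{3-\delta}$ for small $r$. As in Step 4 of Section~\ref{sec:pf}, it follows that $u\in H^1_{\rm loc}(\Rr^3;N)$. Thus $u$ is a solution, analytic off $K$, and Lemma~\ref{lem:cal} provides the required density.

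Every neighbourhood of a point of $K$ contains a translate of a fundamental domain of $\Gamma$, which $f$ maps onto $M$. Hence $u$ has no representative continuous at any point of $K$, and $\Sing u=K$.
\end{proof}

\noindent{\it Remark.} For the target $S^2$ and $d=3$, the space $\ker L(y)$ of a calibrated system has dimension at most two. Indeed, it consists of $3\times2$ matrices and contains none of rank one. If it contained a three-dimensional subspace, then for each unit $w\in\Rr^2$ the map $p\mapsto pw$ would be an isomorphism from that subspace to $\Rr^3$. Its determinant would change sign under $w\mapsto-w$ without vanishing, which is impossible. The systems used above have larger kernels, so a treatment of (\ref{eq:FO}) is likely to need a different argument.

\appendix
\section{The energy estimate for sphere-valued minimisers}

We recall the derivation of (\ref{eq:high}), following \cite{hkl88}. It uses the extension lemma of \cite{hl87,hkl88}: if $m\ge2$, $B$ is a ball and $w\in H^1(B;\Rr^{m+1})$ has its trace in $S^m$, then some $\tilde w\in H^1(B;S^m)$ with the same trace satisfies $\int_B|\nabla\tilde w|^2\le C\int_B|\nabla w|^2$.

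Let $u$ be a minimiser, let $B_{2r}\subset\Omega$, and let $\bar u$ be the mean of $u$ on $B_{2r}$. For $r\le r_1<r_2\le2r$, apply the lemma on $B_{r_2}$ to $w=u-\psi(u-\bar u)$. Here $\psi$ is a cut-off supported in $B_{r_2}$, equal to $1$ on $B_{r_1}$, with $|\nabla\psi|\le2/(r_2-r_1)$. Minimality and the positivity of $W$ give
\[
 \int_{B_{r_1}}|\nabla u|^2\le C\int_{B_{r_2}\setminus B_{r_1}}|\nabla u|^2+\frac{C}{(r_2-r_1)^2}\int_{B_{2r}}|u-\bar u|^2 .
\]
Hole-filling and the usual iteration yield
\[
 \int_{B_r}|\nabla u|^2\le\frac{C}{r^2}\int_{B_{2r}}|u-\bar u|^2\le Cr^{d-2}.
\]
Together with the Sobolev--Poincar\'e inequality, the first of these bounds is a reverse H\"older inequality. By Gehring's lemma, there is $q>2$ such that, whenever $B_{4r}\subset\Omega$,
\[
 \Big(r^{-d}\int_{B_r}|\nabla u|^q\Big)^{1/q}\le C\Big(r^{-d}\int_{B_{2r}}|\nabla u|^2\Big)^{1/2}\le\frac Cr .
\]
This is (\ref{eq:high}).

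\end{document}
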